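\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,a4wide,enumitem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\wt}{\widetilde}
\newcommand{\s}[1]{\mathsf{#1}}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}

\title{The realisation of integral cohomology rings is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether a graded ring, finitely generated as an abelian group, is the integral cohomology ring of a topological space, or whether a Poincar\'e duality ring is the cohomology ring of a closed manifold. For simply-connected manifolds we show that the problem is at least as hard as Hilbert's tenth problem over $\Q$, and that it cannot be solved one prime at a time.

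The proofs use rings that force a Massey product to be non-zero, or to be a unit, in every realisation. The same method gives rational Poincar\'e duality algebras, in all large dimensions, that are not the cohomology of any closed manifold.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the problem of deciding which graded rings are cohomology rings. Steenrod \cite{steenrod} posed it for topological spaces, and for manifolds it is the existence half of any classification by cohomological invariants. The rational, simply-connected case is well understood. By Quillen \cite{quillen} and Sullivan \cite{sullivan77}, every finite-dimensional algebra with $H^1=0$ occurs. By Sullivan and Barge \cite{barge}, such an algebra occurs for a closed manifold if it satisfies Poincar\'e duality, subject to further conditions in dimensions divisible by $4$.

Over $\Z$ there are obstructions, such as Adams' theorem on the Hopf invariant \cite{adams}. Complete answers are known for special classes, including polynomial rings (Andersen and Grodal \cite{ag}) and simply-connected $6$-manifolds with torsion-free homology (Wall \cite{wall}, Jupp \cite{jupp}). Crowley and Nordstr\"om \cite{cn} realise a prescribed rational cohomology algebra and Bianchi-Massey tensor by $(n{-}1)$-connected manifolds of dimension up to $5n{-}2$, and part of the integral data in dimension $4n{-}1$. They single out the realisation of whole integral Poincar\'e duality rings by simply-connected manifolds as a hard problem \cite[\S1.3]{cn}. We show that the general realisation problem has no algorithmic solution, and that the simply-connected one contains the problem of finding rational points on varieties.

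Coefficients are in $\Z$ unless indicated. The rings to be realised are graded commutative, have $H^0=\Z$, and are finitely generated as abelian groups. Each is therefore specified by a presentation of its additive group and a finite multiplication table. We call $H$ an \emph{$m$-dimensional Poincar\'e ring} if $H^m\cong\Z$, $H^{>m}=0$, and the products $H^i\times H^{m-i}\to H^m$ are perfect pairings modulo torsion.

\subsection{Undecidability}

Our main result translates Diophantine equations into realisation problems.

\begin{thm}\label{thm:main}
Let $m\geq 280$. There is an algorithm that assigns to each polynomial $f$ with integer coefficients an $m$-dimensional Poincar\'e ring $H_f$, such that the following are equivalent:
\begin{enumerate}
\item $f$ has an integer zero;
\item $H_f$ is the cohomology ring of a topological space;
\item $H_f$ is the cohomology ring of a closed smooth stably parallelisable manifold with fundamental group $\Z$.
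\end{enumerate}
\end{thm}

By Matiyasevich's theorem \cite{matiyasevich}, no algorithm decides (i).

\begin{cor}\label{cor:undecidable}
There is no algorithm that decides whether a given ring is the cohomology ring of a topological space. The same holds with finite complexes, closed topological manifolds or closed smooth manifolds in place of spaces, even if the input is restricted to Poincar\'e rings of a fixed dimension $m\geq280$.
\end{cor}

We have not tried to minimise the dimensions. The algorithm uses one fixed finite complex and one fixed integer, whose existence we prove without computing them.

\subsection{Simply-connected manifolds}

The rings $H_f$ have a class of degree $1$, and the proof of Theorem \ref{thm:main} depends on it. Without such a class we obtain the corresponding statement for rational zeros.

\begin{thm}\label{thm:sc}
Let $m\geq140$. There is an algorithm that assigns to each polynomial $f$ with integer coefficients an $m$-dimensional Poincar\'e ring $K_f$, vanishing in degrees $1$, $2$ and $3$, such that the following are equivalent:
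\begin{enumerate}
\item $f$ has a rational zero;
\item $K_f$ is the cohomology ring of a closed topological manifold;
\item $K_f$ is the cohomology ring of a closed smooth $3$-connected stably parallelisable manifold.
\end{enumerate}
\end{thm}

An algorithmic solution of the problem raised in \cite{cn} would thus give an algorithm for Hilbert's tenth problem over $\Q$. We do not prove a reduction in the other direction. The construction also shows that realisability is not determined by the completions of a ring.

\begin{thm}\label{thm:hasse}
For each $m\geq140$ there are $m$-dimensional Poincar\'e rings $K$ and $K'$ with $K\otimes\Z_q\cong K'\otimes\Z_q$ for every prime $q$, such that $K$ is the cohomology ring of a closed smooth $3$-connected manifold while $K'$ is not the cohomology ring of any closed manifold.
\end{thm}

\subsection{Rational realisation}

The proof of Theorem \ref{thm:main} is insensitive to inverting finitely many primes. As a result, the realisation of algebras by finite complexes and closed manifolds fails even over $\Q$ once classes of degree $1$ are allowed.

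\begin{thm}\label{thm:rational}
For each $m\geq280$ there is an $m$-dimensional Poincar\'e duality algebra over $\Q$, with $H^1=\Q$ and no classes of degree $m/2$, that is not the rational cohomology algebra of any space with finitely generated integral homology. In particular it is not that of a finite complex or of a closed manifold.
\end{thm}

\subsection{Massey products forced by the ring}

Quadratic equations have long been encoded in homotopy theory to prove undecidability; see Anick \cite{anick}, \v{C}adek, Kr\v{c}\'al, Matou\v{s}ek, Vok\v{r}\'inek and Wagner \cite{cadek}, and Manin \cite{manin}. In those works the input is a space or a map. When the input is only a ring, the unknowns must be something that the ring does not see. Ours are the coordinates of a triple Massey product $p$ whose square must vanish. The difficulty is that $p=0$ is always a solution, so the ring has to exclude it.

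For Theorem \ref{thm:sc} we use torsion. Poincar\'e duality modulo $2$ fixes the reduction of $p$. This is modelled on the congruence between the Bianchi-Massey tensor and the linking form in \cite[Corollary 4.2]{cn}.

For Theorem \ref{thm:main} we need a coordinate $p_0$ to be non-zero modulo almost every prime, which finitely many torsion classes cannot arrange. Instead we twist cohomology by the powers of a variable $T$, using the class of degree $1$. From the ring we extract power series in $T-1$ satisfying
\[ \Phi(T_1T_2)-\Phi(T_1)-\Phi(T_2)=(\text{unit})\cdot E(T_1)\,\Gamma(T_2), \]
where $\Phi'(1)$ and $\Gamma'(1)$ are units and $E'(1)=p_0$. Over $\Q$ this has the solution $\Phi=\log T$, $E=0$. In characteristic $q$ there is no logarithm, and the symmetry of the left-hand side then forces $p_0\neq0$. The contrast between the additive and the multiplicative group also underlies the tangent cone theorem of Dimca, Papadima and Suciu \cite{dps}, by which certain rings obstruct formality.

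\section{Quadratic equations and cup products}\label{sec:quadrics}

This section contains the constructions that are common to all the theorems.

\subsection{The ring of a system of quadrics}

Let $P=\Z^{r+1}$, with elements $n=(n_0,\dots,n_r)$. A \emph{system of quadrics} is a tuple $e=(e_1,\dots,e_k)$ of symmetric bilinear forms on $P$ with every $e_i(n,n)$ even. A \emph{zero} of $e$ is a vector $p$ with $e_i(p,p)=0$ for all $i$.

Define a ring $A=A(e)$ whose non-zero groups are
\[ A^0=\Z,\quad A^4=\Z b,\quad A^8=\Z b^2,\quad A^{34}=P,\quad A^{38}=bP\cong P,\quad
A^{64}=\bigoplus_i\Z g_i,\quad A^{68}=\bigoplus_i\Z\varepsilon_i . \]
The products are those indicated by the notation, together with
\[ nn'=\sum_i e_i(n,n')\,\varepsilon_i \quad (n,n'\in P), \qquad bg_i=\varepsilon_i . \]
All other products in positive degrees vanish. For any $p\in P$, let $A_p=A\oplus\Z s$ with $s$ of degree $30$. This is an $A$-module by the rules
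\begin{equation}\label{eq:s}
bs=p,\qquad b^2s=bp,\qquad ns=\sum_i e_i(p,n)\,g_i,\qquad (bn)s=\sum_i e_i(p,n)\,\varepsilon_i ,
\end{equation}
the remaining products being zero for reasons of degree. Throughout we write $J=S^{30}\times S^4$.

\begin{lem}\label{lem:complex}
Let $p\in P$ be a zero of $e$, and let $z\in\Hom(P,\Z)$ satisfy $z(p)=1$. Then there is a finite $3$-connected complex $X(p)\supset J$ of dimension at most $68$ with $H^*(X(p))\cong A_p$, where $A$ is a subring and $s^2=0$. The classes $s$ and $b$ restrict to the generators of the factors of $J$, and $n\in P$ restricts to $z(n)\,sb$.
\end{lem}

\begin{proof}
Let $L\subset\Hom(P,\Z)$ be the annihilator of $p$, so that $\Hom(P,\Z)=\Z z\oplus L$. Since $p$ is a zero, $l_i:=e_i(p,\cdot)$ lies in $L$, and
\[ e_i=z\otimes l_i+l_i\otimes z+e_i' \]
with $e_i'\in L\otimes L$ symmetric and even. Let $W$ be a wedge of $34$-spheres with $\pi_{34}(W)=L$, and set
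\[ X_1=(S^{30}\times\mathbb{H}P^2)\cup_{S^4}(S^4\times W). \]
Identify $H_{34}(X_1)$ with $\Z z\oplus L$, where $z$ is the class of $J$. Then $H^{34}(X_1)=P$, $sb=p$, and multiplication by $b$ is an isomorphism $H^{34}(X_1)\to H^{38}(X_1)$.

Form $X_2$ by attaching, for each $i$, a $64$-cell along the Whitehead product of $S^{30}$ and $l_i$, and let $g_i$ be the dual class. We now have compatible maps to $X_2$ from $S^{30}\times S^4$, $S^{30}\times S^{34}$ and $S^4\times S^{34}$, where $S^{34}$ maps by $l_i$. Composing with the attaching map of the top cell of $S^{30}\times S^4\times S^{34}$ gives $\omega_i\in\pi_{67}(X_2)$. Since $e_i'$ is even, there is a sum of Whitehead products $\omega_i'\in\pi_{67}(W)$ whose mapping cone has cup product form $e_i'$. Let $X(p)$ be obtained by attaching $68$-cells along the classes $\omega_i+\omega_i'$, with dual classes $\varepsilon_i$.

All cells have even dimension. The value of a product of two classes of positive degree on a $68$-cell is additive in the attaching map. For $\omega_i$ it is computed by pulling back to $S^{30}\times S^4\times S^{34}$. This gives $z(n)l_i(n')+l_i(n)z(n')$ for $nn'$, and $\delta_{ij}$ for $bg_j$. The class $\omega'_i$ contributes $e_i'(n,n')$ and $0$ respectively. Pulling back to $S^{30}\times S^{34}$ gives $ns=\sum l_i(n)g_i$. The rest of \eqref{eq:s} follows by associativity.
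\end{proof}

The subring $A$ does not depend on $p$. We will hide the solution by arranging that $s$ is no longer an integral class.

\subsection{Boundaries of thickenings}

Let $H$ be a ring and $G$ a homologically graded $H$-module. Define a ring $D_m(H,G)$ with $H^i\oplus G_{m-i}$ in degree $i$. The product of $H$ with $G$ is the module structure, with the usual signs, and $G\cdot G=0$. Suppose that $H$ and $G$ vanish above degree $n<m/2$, that $G_0=\Z$, and that the action identifies $H^i$ modulo torsion with $\Hom(G_i,\Z)$. Then $D_m(H,G)$ is a Poincar\'e ring.

\begin{lem}\label{lem:double}
Let $X$ be a connected finite complex of dimension at most $n$, and let $m\geq 2n+2$. Then there is a closed smooth stably parallelisable $m$-manifold $M$, with an $(m{-}n)$-connected map to $X$, such that $H^*(M)\cong D_m(H^*(X),H_*(X))$.
\end{lem}

\begin{proof}
Replace $X$ by a simplicial complex embedded in $\R^{m+1}$, and let $M$ be the boundary of a smooth regular neighbourhood $V$. By general position $M\to V\simeq X$ is $(m{-}n)$-connected. Lefschetz duality turns the sequence of the pair $(V,M)$ into an exact sequence of $H^*(X)$-modules
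\[ H_{m+1-i}(X)\to H^i(X)\to H^i(M)\to H_{m-i}(X)\to H^{i+1}(X). \]
So $H^i(M)=H^i(X)$ for $i\leq n$ and $H^i(M)=H_{m-i}(X)$ for $i>n$. Products of two classes of the second kind vanish because $2(m-n)>m$.
\end{proof}

\subsection{Diophantine reductions}

We use the fact that for each prime $q$ the local ring $\Z_{(q)}$ is Diophantine over $\Q$. That is, there is an integer polynomial $g_q$ such that $x\in\Q$ lies in $\Z_{(q)}$ if and only if $g_q(x,\cdot)$ has a rational zero. This goes back to J.~Robinson \cite{robinson}; see \cite[Chapter 4]{shlapentokh}.

\begin{lem}\label{lem:dioph}
\hfill
\begin{enumerate}
\item Fix $N\geq1$. From a polynomial $f$ one can compute a system of quadrics $e$ with the following properties. If $f$ has an integer zero then $e$ has an integer zero with $p_0=1$. If $e$ has a zero over $\Z[1/N]$ with $p_0=1$ then $f$ has an integer zero.
\item From $f$ one can compute a system of quadrics $e$ that has an integer zero congruent to $(1,0,\dots,0)$ modulo $2$ if and only if $f$ has a rational zero.
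\end{enumerate}
\end{lem}

\begin{proof}
For an integer polynomial $g(x,y)$ of degree $d$, consider the system
\[ g^\dagger:\qquad y_0^{\,d}\,g(x,y/y_0)=0,\qquad y_0=1+t_1^2+t_2^2+t_3^2+t_4^2 . \]
If $x$ is integral and $g(x,\cdot)$ has a rational zero, then $g^\dagger$ has an integer solution with that $x$, by Lagrange's theorem. Conversely, a rational solution of $g^\dagger$ gives a rational zero of $g(x,\cdot)$. Moreover, introducing a new variable for each monomial replaces any system by one of degree at most $2$ that is equivalent to it over every ring.

For (i), take $f(x_1,\dots,x_l)=0$ together with a copy of $g_q^\dagger$ for each variable $x_i$ and each prime $q\mid N$. In a solution over $\Z[1/N]$ the $x_i$ must be integers. Reduce to degree $2$, homogenise with $p_0$, and multiply the equations by $2$.

For (ii), take $f^\dagger$, with no parameter $x$, and reduce to degree $2$. Substitute $p_i/2p_0$ for the $i$th variable and multiply the equations by $8p_0^2$.
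\end{proof}

\section{A complex with infinite cyclic fundamental group}\label{sec:Y}

In this section we construct the fixed complex used in Theorem \ref{thm:main}, and combine its cohomology with $A(e)$. The properties that we need are as follows.

\begin{prop}\label{prop:Y}
There are a finite complex $Y$ of dimension at most $132$ with $\pi_1(Y)=\Z$, a map $j\colon J\times S^3\to Y$ and an integer $N_0$, such that the following hold for $R=\Z[1/N]$ whenever $N_0\mid N$.
\begin{enumerate}
\item The classes $[S^{30}]$ and $[S^{30}\times S^3]$ map to zero in $H_*(Y;\Z)$. The map $j^*$ is an isomorphism on $H^3(-;R)$ and on $H^{34}(-;R)$.
\item Let $\xi$ and $\eta$ generate $H^1(Y;R)\cong R$ and $H^3(Y;R)\cong R$. Then $H^*(Y;R)$ is free over $R[\eta]/(\eta^2)$. For $i=30$ and $80$, multiplication by $\xi$ is an isomorphism $H^i(Y;R)\to H^{i+1}(Y;R)$.
\item The ring $\bar H=H^*(Y;R)/(\eta)$ vanishes in odd degrees above $19$ and in degrees $60$ and $68$. It has rank one in degrees $28,30,34,78,80,86$, with generators $u',u,z,v',v,w$ respectively.
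\item There are $b,c,a,a'\in\bar H$ of degrees $4,6,16,18$ such that $\bar H$ has rank one in degrees $40$, $46$, $110$, $126$, with generators
\[ cz,\qquad au=a'u',\qquad uv,\qquad auv=czw , \]
while $av$ and $bcw$ form a basis of $\bar H^{96}$ and $a'v'=av+bcw$.
\end{enumerate}
\end{prop}

We first write down the homology of a covering space, and then realise it.

\subsection{A coalgebra with two operators}

Let $\Lambda=\Q[T^{\pm1}]$. Consider three cocommutative coalgebras over $\Q$, all concentrated in even degrees:
\begin{itemize}
\item $C_K=H_*(S^{16}\vee S^{18}\vee(S^4\times S^6);\Q)$, with basis $1,\s a,\s a',\s b,\s c,\s{bc}$ in degrees $0,16,18,4,6,10$;
\item $C_U=\Q\oplus\Lambda\s u\oplus\Lambda\s u'$, with $\s u,\s u'$ in degrees $30,28$;
\item $C_V=\Q\oplus\Lambda\s v\oplus\Lambda\s v'\oplus\Lambda\s w$, with $\s v,\s v',\s w$ in degrees $80,78,86$.
\end{itemize}
In $C_U$ and $C_V$ all elements of positive degree are primitive. Let $T_1$ and $T_2$ be the automorphisms of $C_K\otimes C_U\otimes C_V$ given by the action of $T$ on $C_U$ and $C_V$ respectively, and let $T$ act on the tensor product as $T_1T_2$. Define a coderivation $\theta$ of degree $2$ that is zero on $C_K$ and is $\Lambda$-linear on $C_U$ and $C_V$, by
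\[ \theta\s u'=(T_1-1)\s u,\qquad\theta\s v'=(T_2-1)\s v,\qquad\theta\s u=\theta\s v=\theta\s w=0 . \]
We omit tensor signs within elements of the tensor product, and put
\[ \s t=\s{auv}+\s{a'u'v}+T_1\,\s{a'uv'}+(T_1-1)\,\s{bcuw}. \]
Let $C$ be the sum of $C_K$ and the free $\Lambda$-module with the following basis, listed by degree.
\[
\begin{array}{rl@{\qquad}rl@{\qquad}rl}
28&\s u' &78&\s v' &108&\s{u'v}+T_1\s{uv'}\\
30&\s u &80&\s v &110&\s{uv}\\
34&(T_1-1)\s{bu} &86&\s w &116&(T_1-1)\s{uw}\\
36&(T_1-1)\s{cu} &90&\s{bw} &120&(T_1-1)\s{buw}\\
40&(T_1-1)\s{bcu} &92&\s{cw} &122&(T_1-1)\s{cuw}\\
46&\s{au}+\s{a'u'} &96&\s{av}-\s{bcw},\ \ \s{a'v'}+\s{bcw} &126&\s t\\
48&\s{a'u} &98&\s{a'v} &128&\s{a'uv}
\end{array}
\]

\begin{lem}\label{lem:C}
$C$ is a subcoalgebra, and $\theta C\subseteq(T-1)C$.
\end{lem}

\begin{proof}
The reduced coproduct of $\s t$ is the symmetrisation of
\begin{align*}
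&\s a\otimes\s{uv}+\s a'\otimes(\s{u'v}+T_1\s{uv'})+\s{bc}\otimes(T_1-1)\s{uw}
+\s b\otimes(T_1-1)\s{cuw}+\s c\otimes(T_1-1)\s{buw}\\
&+(\s{au}+\s{a'u'})\otimes\s v+T_1\s{a'u}\otimes\s v'+(T_1-1)\s{bcu}\otimes\s w
+(T_1-1)\s{bu}\otimes\s{cw}+(T_1-1)\s{cu}\otimes\s{bw}\\
&+\s u\otimes(\s{av}-\s{bcw})+T_1\s u\otimes(\s{a'v'}+\s{bcw})+\s u'\otimes\s{a'v}.
\end{align*}
This lies in $C\otimes C$, because $T_1=T$ on elements that involve no letter from $C_V$. For every other basis element, each way of splitting the letters of each monomial into two groups already gives an element of $C\otimes C$.

The basis elements in degrees $28$, $46$, $78$, $108$, $126$, and the second one in degree $96$, are each mapped by $\theta$ to $T-1$ times the basis element two degrees higher. In degrees $108$ and $126$ this is the identity
\[ (T_1-1)+T_1(T_2-1)=T_1T_2-1 . \]
The other basis elements are mapped to zero.
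\end{proof}

\subsection{Proof of Proposition \ref{prop:Y}}

By Quillen \cite[Theorem I]{quillen}, the homotopy category of simply-connected pointed rational spaces is equivalent to that of cocommutative differential graded coalgebras that are $\Q$ in degree $0$ and zero in degree $1$. The equivalence preserves the homology coalgebra, and no finiteness hypothesis is needed. Tensor products correspond to products, as they are the categorical products.

Let $\wt F_0$ correspond to $C$ with zero differential. We realise the following three coalgebra maps:
\begin{itemize}
\item the automorphism $T$ of $C$;
\item the map $H_*(S^2;\Q)\otimes C\to C$ given by $1\otimes x\mapsto x$ and $[S^2]\otimes x\mapsto\theta x$;
\item the map $H_*(J;\Q)\to C$ given by $[S^{30}]\mapsto(T_1-1)\s u$, $[S^4]\mapsto\s b$ and $[J]\mapsto(T_1-1)\s{bu}$.
\end{itemize}
This gives $T\colon\wt F_0\to\wt F_0$, $\wt\mu\colon S^2\times\wt F_0\to\wt F_0$ and $j_0\colon J\to\wt F_0$. Up to homotopy $\wt\mu$ commutes with $T$. Since $\theta$ vanishes on the image of the third map, $\wt\mu\circ(\mathrm{id}\times j_0)$ is homotopic to $j_0\circ\mathrm{pr}_2$.

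Let $F_0$ be the mapping torus of $T$. Its universal cover is equivalent to $\wt F_0$. The map $\wt\mu$ extends to $\mu\colon S^2\times F_0\to F_0$. The restriction of $\mu$ to $\{*\}\times F_0$ is a homotopy equivalence that is homotopic to the inclusion on $\wt F_0$. Composing with its inverse, we may assume that this restriction is the identity. Use $\mu$ as a clutching map to form
\[ Y_0=F_0\cup_\mu(D^3\times F_0), \]
which is equivalent to a fibration over $S^3$ with fibre $F_0$. The homotopy above extends $j_0$ to a map $J\times S^3\to Y_0$ that is an isomorphism on $H^3(-;\Q)$.

We now check the assertions for $Y_0$ with rational coefficients. In even degrees $H^*(F_0;\Q)$ is the algebra of $T$-invariant functionals on $C$. In odd degrees the free $\Lambda$-modules contribute nothing, and the cohomology is $\xi$ times the dual of $C_K$. The Wang derivation of $Y_0\to S^3$ vanishes on the even classes by Lemma \ref{lem:C}. It also vanishes on $\xi$, and hence everywhere. So $H^*(Y_0;\Q)$ is free over $\Q[\eta]/(\eta^2)$, with quotient $H^*(F_0;\Q)$.

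Let $a,a',b,c,u,u',v,v',w$ be the invariant functionals dual to the corresponding basis elements, and let $z$ be dual to $(T_1-1)\s{bu}$. Then (iii) and (iv) are read off from the table and the coproduct. For example, on the two basis elements of degree $96$ the classes $av$, $bcw$ and $a'v'$ take the values $(1,0)$, $(-1,1)$ and $(0,1)$.

For the universal cover $\wt Y_0$, the Wang sequence shows that the rational homology is the cokernel of $\theta$ in even degrees, and the kernel of $\theta$ shifted by $3$ in odd degrees. In particular it is finitely generated over $\Lambda$ and vanishes above degree $131$. For $i=30$ and $80$ it is $\Lambda/(T-1)$. The exact sequence
\[ H^i(\wt Y_0;\Q)\xrightarrow{\,T-1\,}H^i(\wt Y_0;\Q)\longrightarrow H^{i+1}(Y_0;\Q) \]
then shows that $\xi u\neq0$ and $\xi v\neq0$. The groups $H^{31}(Y_0;\Q)$ and $H^{81}(Y_0;\Q)$ are spanned by $\eta u'$ and $\eta v'$, so (ii) holds. For (i), the class $z$ is non-zero on $J$, while $u$ vanishes on $S^{30}$. Since $u$ and $\eta u$ span $H^{30}$ and $H^{33}$, the classes $[S^{30}]$ and $[S^{30}\times S^3]$ are rationally trivial in $Y_0$.

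Next we pass to a finite complex. Start from $K=S^1\vee(J\times S^3)$, with a map to $Y_0$ that is an isomorphism on $\pi_1$. Suppose that $H_i(\wt Y_0,\wt K;\Q)=0$ for $i<n$. By the rational relative Hurewicz theorem,
\[ \pi_n(Y_0,K)\otimes\Q\cong H_n(\wt Y_0,\wt K;\Q). \]
This is finitely generated over the Noetherian ring $\Lambda$, so we can kill it by adding finitely many $n$-cells to $K$. After doing so for all $n\leq131$, the only remaining relative group is in degree $132$. It embeds in the module of cellular $131$-chains of $\wt K$, so it is free, as $\Lambda$ is a principal ideal domain. Attaching $132$-cells along a basis gives a finite complex $Y\supset J\times S^3$ and a map $Y\to Y_0$ that is an isomorphism on $\pi_1$ and on rational cohomology.

The classes $[S^{30}]$ and $[S^{30}\times S^3]$ are torsion in $H_*(Y)$. Let $j$ be the inclusion, precomposed with a self-map of $S^{30}$ of non-zero degree that kills them. The remaining assertions hold over $\Q$ and concern a finitely generated abelian group, so they hold after inverting a suitable $N_0$. \qed

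\smallskip
The groups $H_i(K(\Z,3))$ are finite for $i>3$. We enlarge $N_0$ so that it is divisible by their orders for $3<i\leq140$, and keep $Y$, $j$ and $N_0$ fixed from now on.

\subsection{The rings $H(e)$}\label{subsec:He}

Let $\cale=H^*(S^3)$, and let $A_J\subset H^*(J)$ be the subring spanned by $1$, $b$ and $sb$. By Proposition \ref{prop:Y}(i), $j^*$ takes values in $A_J\otimes\cale$, and $j_*$ factors through the dual group $(A_J\otimes\cale)^\vee$. For a system of quadrics $e$, define a surjective ring homomorphism $A(e)\to A_J$ by $b\mapsto b$ and $n\mapsto n_0\,sb$ for $n\in P$. Set
\[ H(e)=H^*(Y)\times_{A_J\otimes\cale}(A(e)\otimes\cale),\qquad
G(e)=H_*(Y)\oplus_{(A_J\otimes\cale)^\vee}(A(e)\otimes\cale)^\vee . \]
The first is a fibre product of rings, and the second is a pushout of $H(e)$-modules. Both can be computed from $e$. The group $\Hom(G(e),\Z)$ is $H(e)$ modulo torsion, so $D_m(H(e),G(e))$ is a Poincar\'e ring for $m\geq280$. It agrees with $H(e)$ in degrees up to $140$.

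\begin{lem}\label{lem:exist}
If $e$ has an integer zero with $p_0=1$, then $H(e)$ and $G(e)$ are the cohomology ring and the homology module of a finite complex of dimension at most $132$ with fundamental group~$\Z$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:complex} with $z(n)=n_0$, and let $X=Y\cup_j(X(p)\times S^3)$. The restriction $H^*(X(p))\to H^*(J)$ is onto. By Mayer--Vietoris, $H^*(X)$ is therefore the fibre product of $H^*(Y)$ and $A_p\otimes\cale$ over $H^*(J)\otimes\cale$, and $H_*(X)$ is the corresponding pushout.

The elements of $A_p\otimes\cale$ that restrict into $A_J\otimes\cale$ are exactly those of $A\otimes\cale$. Dually, the homology classes dual to $\Z s\otimes\cale$ die in $Y$. This gives $H(e)$ and $G(e)$.
\end{proof}

Now let $R=\Z[1/N]$ with $N_0\mid N$. We record the structure of $H(e)\otimes R$.

\begin{lem}\label{lem:B}
Proposition \ref{prop:Y}\textup{(ii)} holds for $H(e)\otimes R$. The ring $B=(H(e)\otimes R)/(\eta)$ maps onto $\bar H$, isomorphically outside degrees $8,34,38,64,68$. Moreover $B^{34}=P\otimes R$ and $B^{68}=\bigoplus_iR\varepsilon_i$. After rescaling $z$ and $w$ by units we have, for $n,n'\in B^{34}$,
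\[ bu=0,\qquad cn=n_0\,cz,\qquad nn'=\sum_ie_i(n,n')\,\varepsilon_i . \]
\end{lem}

\begin{proof}
Let $I$ be the kernel of $A(e)\to A_J$, which lies in degrees $8,34,38,64,68$. There is an exact sequence
\[ 0\to I\otimes\cale\otimes R\to H(e)\otimes R\to H^*(Y;R)\to0 . \]
The outer terms are free over $R[\eta]/(\eta^2)$, because $\eta$ restricts to a generator on $S^3$. Hence so is the middle term, and $0\to I\otimes R\to B\to\bar H\to0$ is exact. The group $I\otimes\cale$ vanishes in degrees $1,3,30,31,80,81$, which gives the rest of (ii).

The projection $B\to A(e)\otimes R$ is an isomorphism in degree $34$ by Proposition \ref{prop:Y}(i), and in degree $68$ because $\bar H^{68}=0$. It sends $u$ to zero. This gives the first and third formulas. If we normalise $z$ to restrict to $sb$, then $n$ maps to $n_0z$ in $\bar H$, which gives the second.
\end{proof}

\section{Recovering a solution from a space}\label{sec:recover}

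The aim of this section is the following converse to Lemma \ref{lem:exist}. It makes no assumption on the fundamental group.

\begin{prop}\label{prop:recover}
Let $R=\Z[1/N]$ with $N_0\mid N$. Let $Z$ be a space with finitely generated integral homology in each degree, and suppose that $H^*(Z;R)\cong H(e)\otimes R$ as rings truncated above degree $140$. Then $e$ has a zero $p\in P\otimes R$ such that $p_0$ is a unit of $R$.
\end{prop}

\subsection{The Wang derivation}

We may assume that $Z$ is a connected CW complex. Choose integral classes $\xi$ and $\eta$ that generate $H^1(Z;R)$ and $H^3(Z;R)$. Replace the map classifying $\eta$ by a fibration
\[ F\to Z\to K(\Z,3). \]
Let $\mathcal L$ be a local system of $R$-modules on $Z$. By the choice of $N_0$, among the columns up to $140$ of the Serre spectral sequence with coefficients in $\mathcal L$, only columns $0$ and $3$ are non-zero. The differential $d_3$ is an operator
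\[ \theta\colon H^i(F;\mathcal L)\to H^{i-2}(F;\mathcal L). \]
It is natural in $\mathcal L$, and is a derivation for the cup products defined by any pairing of local systems. For $i\leq135$ the relative spectral sequence gives $H^{i+1}(Z,F;\mathcal L)\cong H^{i-2}(F;\mathcal L)$. Up to sign, this identifies $\theta$ with the coboundary of the pair, and the composition
\[ H^{i-2}(Z;\mathcal L)\to H^{i-2}(F;\mathcal L)\to H^{i+1}(Z;\mathcal L) \]
with multiplication by $\eta$.

\begin{lem}\label{lem:fibre}
In degrees up to $130$, restriction induces an isomorphism $B\cong H^*(F;R)$, and $\theta$ vanishes on $H^*(F;R)$.
\end{lem}

\begin{proof}
Suppose by induction that restriction is onto in degrees below $i$, and let $\alpha\in H^i(F;R)$. Write $\theta\alpha=\beta|_F$. Exactness gives $\eta\beta=0$. By freeness $\beta$ is a multiple of $\eta$, so $\theta\alpha=0$ and $\alpha$ extends to $Z$. The kernel of restriction in degree $i$ is the image of $H^{i-3}(F;R)$, which is $\eta H^{i-3}(Z;R)$.
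\end{proof}

\subsection{Twisted coefficients}

Let $S$ be $R[[x]]$ or $R[[x_1,x_2]]$, and let $\mm$ be the ideal generated by the variables. Write $T=1+x$ and $T_i=1+x_i$. For $\chi\in1+\mm$, let $S_\chi$ be the local system with stalk $S$ on which a loop $\gamma$ acts by $\chi^{\langle\xi,\gamma\rangle}$. Multiplication gives pairings $S_\chi\otimes S_{\chi'}\to S_{\chi\chi'}$, and reduction modulo $\mm$ gives a map from $S_\chi$ to the constant system $R$.

\begin{lem}\label{lem:free}
Let $i$ be even, with $28\leq i\leq126$. Then every element of $B^i$ lifts to $H^i(F;S_\chi)$, and any lift of a basis of $B^i$ is a basis of this $S$-module.
\end{lem}

\begin{proof}
The quotients $\mm^k/\mm^{k+1}$ are constant systems of finite rank, and $B^{i\pm1}=0$. By induction on $k$ we have $H^{i\pm1}(F;S_\chi/\mm^k)=0$, and there are exact sequences
\[ 0\to B^i\otimes\mm^k/\mm^{k+1}\to H^i(F;S_\chi/\mm^{k+1})\to H^i(F;S_\chi/\mm^k)\to0 . \]
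So classes lift, and by the five lemma a lift of a basis is a basis over $S/\mm^k$. The cochain complex of $S_\chi$ is the inverse limit of those of the $S_\chi/\mm^k$, along surjections. The $\lim^1$ term vanishes because the groups in degree $i-1$ are zero, and the claim follows.
\end{proof}

For each basis element $\alpha$ of $B$ in this range of degrees, choose a lift $\alpha(T)\in H^*(F;R[[x]]_T)$. Substituting $\chi$ for $T$ gives a class $\alpha(\chi)\in H^*(F;S_\chi)$. By naturality, linear relations involving the $\alpha(T)$, the operator $\theta$ and multiplication by $B$ are preserved by this substitution. Call a series in $R[[x]]$ \emph{simple} if it is $x$ times a unit.

\begin{lem}\label{lem:simple}
We have $\theta u(T)=\phi(T)u'(T)$ and $\theta v(T)=\psi(T)v'(T)$, where $\phi$ and $\psi$ are simple.
\end{lem}

\begin{proof}
The series exist by Lemma \ref{lem:free}, and have no constant term by Lemma \ref{lem:fibre}. To find the linear term of $\phi$, use the local system $\mathcal L=R[[x]]_T/(x^2)$. It is an extension of $R$ by $R$, with connecting homomorphism $\pm\xi\cup{}$.

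Choose a cochain $\omega\in C^{30}(Z;\mathcal L)$ that reduces to a cocycle representing $u$ on $Z$, and whose restriction to $F$ is a cocycle representing $u(T)$ modulo $x^2$. Then $d\omega=x\gamma$ for a cocycle $\gamma\in C^{31}(Z,F;R)$. The class of $\gamma$ in $H^{31}(Z,F;R)\cong H^{28}(F;R)$ is $\pm\phi'(1)u'$, and its class in $H^{31}(Z;R)$ is $\pm\xi u$. The latter generates $H^{31}(Z;R)\cong R$, so $\phi'(1)$ is a unit. The argument for $\psi$ is the same.
\end{proof}

\subsection{Proof of Proposition \ref{prop:recover}}

Let $\nu_0,\dots,\nu_r$ be the standard basis of $P$, and write
\[ b\,u(T)=\sum_ip_i(T)\,\nu_i(T). \]
The series $p_i(T)$ have no constant term, since $bu=0$. Define $p\in P\otimes R$ to be the vector of their linear coefficients, $p=(p_0'(1),\dots,p_r'(1))$.

We first show that $p$ is a zero of $e$. Since $B^{60}=0$, we have $u(T_1)u(T_2)=0$. Hence
\[ 0=\big(b\,u(T_1)\big)\big(b\,u(T_2)\big)
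=\sum_i\big(e_i(p,p)\,x_1x_2+\text{terms in }\mm^3\big)\,\varepsilon_i(T_1T_2), \]
and so $e_i(p,p)=0$ for every $i$.

It remains to show that $p_0$ is a unit. Let $y=cz$, the generator of $B^{40}$. By Lemma \ref{lem:B},
\begin{equation}\label{eq:E}
bc\,u(T)=E(T)\,y(T),\qquad\text{where } E(1)=0 \text{ and } E'(1)=p_0 .
\end{equation}
Put $o=uv\in B^{110}$. By Proposition \ref{prop:Y}(iv) and Lemma \ref{lem:free}, the classes $a\,u(T)$ and $a\,o(T)$ are bases in degrees $46$ and $126$, and $a\,v(T)$, $bc\,w(T)$ is a basis in degree $96$. So there are series $\Phi_1,\Phi_2,\Phi_3,\Gamma$ with
\begin{align*}
a'\,\theta u(T)&=\Phi_1(T)\,a\,u(T),\\
a'\,\theta v(T)&=\Phi_2(T)\,a\,v(T)+\Gamma(T)\,bc\,w(T),\\
a'\,\theta o(T)&=\Phi_3(T)\,a\,o(T).
\end{align*}
Because $a'u'=au$ and $a'v'=av+bcw$, Lemma \ref{lem:simple} shows that $\Phi_1$, $\Phi_2$ and $\Gamma$ are simple.

The product $u(T_1)v(T_2)$ is a multiple of $o(T_1T_2)$ by an element of $S=R[[x_1,x_2]]$, and $\theta$ is $S$-linear. Therefore
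\[ a'\,\theta\big(u(T_1)v(T_2)\big)=\Phi_3(T_1T_2)\,a\,u(T_1)v(T_2). \]
Both $a\,u(T_1)v(T_2)$ and $y(T_1)w(T_2)$ are bases in degree $126$, so the second is $\kappa$ times the first for a unit $\kappa\in S$. The Leibniz rule and \eqref{eq:E} now give
\[ \Phi_3(T_1T_2)=\Phi_1(T_1)+\Phi_2(T_2)+\kappa\,E(T_1)\,\Gamma(T_2). \]
Setting $T_1=1$ and then $T_2=1$ shows that $\Phi_1=\Phi_2=\Phi_3$. Calling this simple series $\Phi$, we have
\begin{equation}\label{eq:functional}
\Phi(T_1T_2)-\Phi(T_1)-\Phi(T_2)=\kappa\,E(T_1)\,\Gamma(T_2).
\end{equation}

Reduce \eqref{eq:functional} modulo a prime $q\nmid N$. If $E$ were zero, then differentiating in $T_2$ at $T_2=1$ would give
\[ \Phi'(T)=\frac{\Phi'(1)}{1+x}. \]
The coefficient of $x^{q-1}$ on the right is non-zero. That is impossible for a derivative in characteristic $q$. So $E$ vanishes to some finite order $k\geq1$ modulo $q$. The homogeneous part of lowest degree on the right of \eqref{eq:functional} is then a non-zero multiple of $x_1^kx_2$. The left-hand side is symmetric in $x_1$ and $x_2$, so $k=1$.

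Thus $p_0=E'(1)$ is non-zero modulo every prime of $R$, and is a unit. \qed

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:rational}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Given $f$, let $e$ be the system of Lemma \ref{lem:dioph}(i) for $N=N_0$, and set
\[ H_f=D_m(H(e),G(e)). \]
Lemmas \ref{lem:exist} and \ref{lem:double} show that (i) implies (iii), and (iii) clearly implies (ii).

Suppose that $H^*(Z)\cong H_f$. A space whose integral cohomology groups are finitely generated has finitely generated homology groups \cite[Proposition 3F.12]{hatcher}. So $H^*(Z;R)\cong H_f\otimes R$ for $R=\Z[1/N_0]$, and Proposition \ref{prop:recover} gives a zero of $e$ over $R$ with $p_0$ a unit. Dividing by $p_0$ and applying Lemma \ref{lem:dioph}(i), we find an integer zero of $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
Take $P=\Z$ with the single form $e(n,n')=2nn'$, and consider the algebra $D_m(H(e),G(e))\otimes\Q$. Suppose it is the rational cohomology of a space $Z$ with finitely generated homology. In degrees up to $140$ the isomorphism is then defined over $\Z[1/N]$ for some multiple $N$ of $N_0$. Proposition \ref{prop:recover} gives a unit $p_0$ with $2p_0^2=0$, a contradiction.
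\end{proof}

\section{Simply-connected manifolds}\label{sec:sc}

We now hide the class $s$ in a different way, by turning the sphere $S^{30}$ into a homology class of order $2$.

\subsection{The rings $K(e,\bar p)$}

Let $Y'$ be obtained from $S^{15}\vee S^{16}\vee S^{30}$ by attaching a $31$-cell along $[\iota_{15},\iota_{16}]+2\iota_{30}$. Its reduced cohomology is generated by classes $h$ and $h'$ of degrees $15$ and $16$, and by their product $hh'$, which has order $2$.

Let $e$ be a system of quadrics and $\bar p\in P/2P$ a non-zero vector. Choose any lift $p\in P$, and let $\tau$ be the element of the dual module $A_p^\vee$ that is dual to $s$. By \eqref{eq:s}, the $A$-module $A_p^\vee/2\tau$ depends only on $\bar p$. Set
\[ H'=A\times_\Z H^*(Y'),\qquad G'=(A_p^\vee/2\tau)\oplus H_{15}(Y')\oplus H_{16}(Y'). \]
Here $H'$ acts on the first summand through $A$, and on the other two by the cap product of $Y'$. For $m\geq140$, define $K(e,\bar p)=D_m(H',G')$.

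\begin{prop}\label{prop:sc}
If $e$ has an integer zero that reduces to $\bar p$, then $K(e,\bar p)$ is the cohomology ring of a closed smooth $3$-connected stably parallelisable manifold. Conversely, if $K(e,\bar p)$ is the cohomology ring of a closed topological manifold, then $e$ has such a zero.
\end{prop}

\begin{proof}
Given the zero $p$, we may divide by an odd integer to make it primitive. Lemma \ref{lem:complex} then provides $X(p)$. By Mayer--Vietoris, $Y'\cup_{S^{30}}X(p)$ has cohomology ring $H'$ and homology module $G'$. Now apply Lemma \ref{lem:double}.

Conversely, let $M$ be a closed manifold with $H^*(M)=K(e,\bar p)$. It is necessarily orientable and of dimension $m$. Represent $h$, $h'$ and $b$ by integral cocycles with the same names. Since $hh'$ has order $2$ and $H^{20}(M)=0$, there are cochains with $d\sigma=2hh'$ and $d\gamma=h'b$. Then $\sigma b+2h\gamma$ is a cocycle. Let $p\in H^{34}(M)=P$ be its class.

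We claim that $p$ reduces to $\bar p$. Modulo $2$ the cochain $\sigma$ is a cocycle with Bockstein $hh'\neq0$, so it represents a non-zero class $\bar s\in H^{30}(M;\F_2)$. Moreover $p\equiv\bar sb$. The group $H^{m-30}(M;\F_2)$ is generated by $\tau$, so Poincar\'e duality modulo $2$ forces $\bar s\tau\neq0$. Any $\varphi\in\Hom(P,\Z)=G'_{34}$ is an element of $H^{m-34}(M)$, and $b\varphi=\varphi(\bar p)\tau$ by \eqref{eq:s}. Hence
\[ \varphi(p)\equiv\langle p\varphi,[M]\rangle\equiv\langle\bar sb\varphi,[M]\rangle\equiv\varphi(\bar p)\pmod 2 , \]
which proves the claim.

It remains to show that $p^2=0$. As $H^{68}(M)$ is free, we may work rationally. Up to sign, $p/2$ is the Massey product $\langle h,h',b\rangle$. This has no indeterminacy, because $H^{19}(M;\Q)=H^{30}(M;\Q)=0$. We can therefore compute it in a graded commutative model of $M$, as the class of
\[ \pi=\sigma b+h\gamma,\qquad\text{where now } d\sigma=hh' \text{ and } d\gamma=h'b . \]
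In this model $h^2=0$, so $h\sigma$ is closed. Since $H^{45}(M;\Q)=0$, we have $h\sigma=d\zeta$ for some $\zeta$. Then $\sigma^2-2\zeta h'$ is closed, and it is exact because $H^{60}(M;\Q)=0$. Modulo exact elements,
\[ \pi^2=\sigma^2b^2+2h\sigma\gamma b\equiv2\zeta h'b^2+2h\sigma\gamma b=2\,d(\zeta\gamma b). \]
So $\sum_ie_i(p,p)\varepsilon_i=p^2=0$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:sc} and \ref{thm:hasse}}

\begin{proof}[Proof of Theorem \ref{thm:sc}]
Let $e$ be the system of Lemma \ref{lem:dioph}(ii), let $\bar p=(1,0,\dots,0)$, and set $K_f=K(e,\bar p)$. The equivalences follow from Proposition \ref{prop:sc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hasse}]
Let $P=\Z^8$, let $e$ be the sum of four hyperbolic planes, and let $e'$ be the $E_8$ form. Both are even and unimodular of determinant $1$, so they are isometric over $\Z_q$ for every prime $q$ \cite[\S\S92--93]{omeara}. Let $\bar p$ be the reduction of a primitive zero of $e$, and let $\bar p'$ be its image under an isometry over $\Z_2$.

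The ring $K(e,\bar p)\otimes\Z_q$ is built from the form $e\otimes\Z_q$ and, when $q=2$, the vector $\bar p$. So $K=K(e,\bar p)$ and $K'=K(e',\bar p')$ become isomorphic over every $\Z_q$. By Proposition \ref{prop:sc} the first is realised by a closed smooth $3$-connected manifold. The second is not realised by any closed manifold, because $e'$ is positive definite.
\end{proof}

\begin{thebibliography}{99}

\bibitem{adams}
J.~F. Adams, \emph{On the non-existence of elements of Hopf invariant one}, Ann. of Math. (2) \textbf{72} (1960), 20--104.

\bibitem{ag}
K.~K.~S. Andersen and J.~Grodal, \emph{The Steenrod problem of realizing polynomial cohomology rings}, J. Topol. \textbf{1} (2008), 747--760.

\bibitem{anick}
D.~J. Anick, \emph{Diophantine equations, Hilbert series, and undecidable spaces}, Ann. of Math. (2) \textbf{122} (1985), 87--112.

\bibitem{barge}
J.~Barge, \emph{Structures diff\'erentiables sur les types d'homotopie rationnelle simplement connexes}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{9} (1976), 469--501.

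\bibitem{cadek}
M.~\v{C}adek, M.~Kr\v{c}\'al, J.~Matou\v{s}ek, L.~Vok\v{r}\'inek, and U.~Wagner, \emph{Extendability of continuous maps is undecidable}, Discrete Comput. Geom. \textbf{51} (2014), 24--66.

\bibitem{cn}
D.~Crowley and J.~Nordstr\"om, \emph{The rational homotopy type of $(n{-}1)$-connected manifolds of dimension up to $5n{-}3$}, J. Topol. \textbf{13} (2020), 539--575; arXiv:1505.04184.

\bibitem{dps}
A.~Dimca, S.~Papadima, and A.~I. Suciu, \emph{Topology and geometry of cohomology jump loci}, Duke Math. J. \textbf{148} (2009), 405--457.

\bibitem{hatcher}
A.~Hatcher, \emph{Algebraic topology}, Cambridge University Press, Cambridge, 2002.

\bibitem{jupp}
P.~E. Jupp, \emph{Classification of certain $6$-manifolds}, Proc. Cambridge Philos. Soc. \textbf{73} (1973), 293--300.

\bibitem{manin}
F.~Manin, \emph{Rational homotopy type and computability}, Found. Comput. Math. \textbf{23} (2023), 1817--1849.

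\bibitem{matiyasevich}
Yu.~V. Matiyasevich, \emph{The Diophantineness of enumerable sets}, Dokl. Akad. Nauk SSSR \textbf{191} (1970), 279--282.

\bibitem{omeara}
O.~T. O'Meara, \emph{Introduction to quadratic forms}, Springer-Verlag, Berlin, 1963.

\bibitem{quillen}
D.~Quillen, \emph{Rational homotopy theory}, Ann. of Math. (2) \textbf{90} (1969), 205--295.

\bibitem{robinson}
J.~Robinson, \emph{Definability and decision problems in arithmetic}, J. Symbolic Logic \textbf{14} (1949), 98--114.

\bibitem{shlapentokh}
A.~Shlapentokh, \emph{Hilbert's tenth problem: Diophantine classes and extensions to global fields}, Cambridge University Press, Cambridge, 2007.

\bibitem{steenrod}
N.~E. Steenrod, \emph{The cohomology algebra of a space}, Enseign. Math. (2) \textbf{7} (1961), 153--178.

\bibitem{sullivan77}
D.~Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. I.H.\'E.S. \textbf{47} (1977), 269--331.

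\bibitem{wall}
C.~T.~C. Wall, \emph{Classification problems in differential topology. V. On certain $6$-manifolds}, Invent. Math. \textbf{1} (1966), 355--374.

\end{thebibliography}

\end{document}
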